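\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Constructing complex structures]
{Constructing complex structures\\ on small exotic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that reverse engineering can be carried out in the complex category. Akhmedov, Baykur and Park used Luttinger surgeries to build exotic symplectic copies of $\CP\#5\CPb$ and $\CP\#7\CPb$. We prove that both manifolds are diffeomorphic to complex surfaces with ample canonical class, so that both admit Einstein metrics. The proof realizes a fiber sum along a genus two surface as a smoothing of a reducible complex surface. The same scheme applies to an exotic $\CP\#6\CPb$. It gives a short construction, without rational blowdowns, of simply-connected surfaces of general type with $p_g=0$ and $K^2=2,3,4$.
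\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Small exotic symplectic $4$-manifolds have come from two main sources. The first is the rational blowdown, with which J. Park \cite{P} obtained an exotic $\CP\#7\CPb$. Lee and Park \cite{LP} then discovered that such a construction can be made holomorphic. This led to simply-connected surfaces of general type with $p_g=0$ and $K^2=2,3,4$ \cite{LP,PPS1,PPS2}, two decades after Barlow's example with $K^2=1$ \cite{Ba}. The second source is reverse engineering \cite{A,AP1,ABP,BK,FPS}, where one kills the fundamental group of a model manifold by Luttinger surgeries. It reaches smaller manifolds, but Luttinger surgery does not respect complex structures. As far as we know, no simply-connected manifold with $b_2^+=1$ and $c_1^2>0$ produced in this way has been shown to be complex. The problem of comparing the two kinds of examples is posed in \cite{ABP}, and Baykur \cite{By} has recently asked whether certain homeomorphism types reached by reverse engineering contain complex surfaces.

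Our first goal is a scheme for performing fiber sums along genus two surfaces holomorphically. Our second goal is to apply it to the exotic symplectic $\CP\#5\CPb$ and $\CP\#7\CPb$ of \cite[Sections 3.3 and 3.2]{ABP}, which we call $X_5$ and $X_7$. We prove that \emph{these very manifolds are diffeomorphic to complex surfaces with ample canonical class} (Theorem~\ref{thm:main}). So the theorem of Lee and Park has a counterpart for reverse engineering. We also obtain a complex exotic $\CP\#6\CPb$ of the same kind (Theorem~\ref{thm:six}).

The starting point is that the block $S^1\times M_K$ of \cite{ABP}, where $M_K$ is $0$ surgery on the trefoil, is a hyperelliptic complex surface. We glue it to a second surface along the union of a fiber and a section, and smooth the result. The usual smoothing criteria \cite{Fr,Tz} ask for the second cohomology of the tangent sheaf to vanish. This is the route of Fantechi, Franciosi and Pardini \cite{FFP}, whose smoothings of non-normal surfaces with $K^2=1$ are the closest earlier work known to us. For our surfaces that group is never zero. However, the node where the fiber meets the section cannot be smoothed inside the hyperelliptic surface, and we show that this rigidity is exactly what cancels the obstruction.

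Let us say plainly what we do not achieve. We reach no new homeomorphism type: complex structures and Einstein metrics on \emph{some} exotic $\CP\#k\CPb$, $k=5,6,7$, were known \cite{LP,PPS1,PPS2,RS}. We do not decide whether the exotic $\CP\#3\CPb$ of \cite{AP1,ABP} is complex, nor whether our surfaces are diffeomorphic to those obtained by rational blowdown.

\medskip
\section{Preliminaries}

\subsection{Fiber sums along resolved nodes}
\label{subsec:sums}

A \emph{nodal pair} $(Y,D)$ consists of a smooth compact complex surface $Y$ and a curve $D$ made of two smooth elliptic curves that meet transversely at a single point $p$. Replacing $xy=0$ by $xy=\delta$ near $p$, with a cutoff, gives a smoothly embedded genus two surface $\Sigma$ homologous to $D$. A circle, which we call the \emph{neck}, separates $\Sigma$ into punctured copies of the two components.

Let $(Y_1,D_1)$ and $(Y_2,D_2)$ be nodal pairs with $n_i=D_i^2>0$, and let $\phi:D_1\to D_2$ be an isomorphism. Blow up $n_i$ points of $\Sigma_i$. Extend $\phi$ over the neck, and form the fiber sum \cite{Go} along the proper transforms. We denote the result by $Y_1\#_\phi Y_2$.

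\begin{lem}\label{lem:choices}
The oriented diffeomorphism type of $Y_1\#_\phi Y_2$ depends only on the oriented smooth pairs $(Y_i,D_i)$ and on the maps that $\phi$ induces between the first homology groups of the components.
\end{lem}

\begin{proof}
An orientation-preserving diffeomorphism of a punctured torus is determined by its action on $H_1$, up to isotopy and boundary twists. So the map $\Sigma_1\to\Sigma_2$ is determined up to Dehn twists about the neck. The loop of resolutions $xy=\delta e^{i\theta}$ extends to an ambient isotopy of $Y_1$ which induces this twist on $\Sigma_1$, so the twists do not matter. Neither do the positions of the blown-up points.

Two lifts of the map to the normal circle bundles differ by a class in $H^1(\Sigma_1;\Z)$. Move one blown-up point around a loop $\gamma$ in $\Sigma_1$. This gives a bundle of blown-up manifolds over $S^1$ containing $\Sigma_1\times S^1$. The Euler class of the normal bundle of $\Sigma_1\times S^1$ has component $\pm{\rm PD}[\gamma]$ in $H^1(\Sigma_1)\otimes H^1(S^1)$. Hence the monodromy fixes $\Sigma_1$ and changes the lift by $\pm{\rm PD}[\gamma]$. These classes generate $H^1(\Sigma_1;\Z)$.
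\end{proof}

All our surfaces $Y_i$ will have $e=\sigma=0$. In that case
\begin{equation}\label{eq:numbers}
e(Y_1\#_\phi Y_2)=4+n_1+n_2,\qquad \sigma(Y_1\#_\phi Y_2)=-n_1-n_2 .
\end{equation}
The meridian of $\Sigma_i$ bounds a punctured exceptional sphere. So $\pi_1(Y_1\#_\phi Y_2)$ is the pushout of $\pi_1(Y_1)\leftarrow\pi_1(\Sigma_1)\to\pi_1(Y_2)$.

\medskip
\subsection{Deformations of singular surfaces}
\label{subsec:def}

Let $X_0$ be a reduced compact complex surface with hypersurface singularities, not necessarily isolated. Put
\[
\Theta_{X_0}=\mathcal{H}om(\Omega^1_{X_0},\cO_{X_0}),\quad
\cT=\mathcal{E}xt^1(\Omega^1_{X_0},\cO_{X_0}),\quad
T^i={\rm Ext}^i(\Omega^1_{X_0},\cO_{X_0}).
\]
First order deformations are classified by $T^1$, and obstructions lie in $T^2$ (cf.\ \cite{Pal}). Where $X_0=\{f=0\}$, the sheaf $\cT$ is $\cO_{X_0}$ modulo the partial derivatives of $f$, and the deformation $f=\epsilon h$ has local class $h$. The local-to-global spectral sequence gives an exact sequence
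\begin{equation}\label{eq:five}
T^1\longrightarrow H^0(\cT)\overset{\partial}{\longrightarrow}H^2(\Theta_{X_0})\longrightarrow T^2\longrightarrow H^1(\cT).
\end{equation}
If a finite group $G$ acts on $X_0$, then (\ref{eq:five}) stays exact on passing to invariants.

\begin{lem}\label{lem:arc}
If $(T^2)^G=0$, then every $v\in(T^1)^G$ is the Kodaira--Spencer class of a proper flat family $\cX\to\Delta$ over a disk with central fiber $X_0$.
\end{lem}

\begin{proof}
Since $G$ is finite and we work over $\C$, equivariant deformations have tangent space $(T^1)^G$ and obstructions in $(T^2)^G$. So $v$ extends to a formal deformation. This is induced by a formal arc in the Kuranishi space of $X_0$, which exists by \cite{Gr}. By Artin's theorem \cite{Ar} there is a convergent arc with the same tangent vector.
\end{proof}

\medskip
\subsection{Ampleness and Einstein metrics}

We will use the following two results. The first is obtained by smoothing the canonical model, and was used for the same purpose in \cite{CL,RS}.

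\begin{thm}[Burns and Wahl \cite{BW}]\label{thm:BW}
A minimal surface $X$ of general type with $H^2(\Theta_X)=0$ is deformation equivalent to a surface with ample canonical class.
\end{thm}

\begin{thm}[Aubin \cite{Au}, Yau \cite{Ya}]\label{thm:AY}
A compact complex manifold with ample canonical class admits a K\"ahler--Einstein metric of negative scalar curvature.
\end{thm}

\medskip
\section{The general smoothing scheme}
\label{sec:general}

Fix nodal pairs and an isomorphism $\phi$ as in Subsection~\ref{subsec:sums}, and use $\phi$ to identify $D_1$ and $D_2$ with one curve $D=D'\cup D''$. Let
\[
X_0=Y_1\cup_D Y_2
\]
be the complex space whose functions are the pairs of functions that agree on $D$. We first describe the sheaves $\cT$ and $\Theta_{X_0}$. Next we show that a general smoothing of $X_0$, if it exists, is the fiber sum. Finally we prove existence when $Y_1$ is hyperelliptic.

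\medskip
\subsection{The singular surface}
\label{subsec:singular}

Along $D\setminus\{p\}$ the surface $X_0$ has normal crossings. Near $p$ choose coordinates $(x,y)$ on each $Y_i$ in which $D_i=\{xy=0\}$ and $\phi$ is the identity. Let $z$ be the function equal to $xy$ on $Y_1$ and to $-xy$ on $Y_2$. Then $x,y,z$ embed $X_0$ near $p$ as
\begin{equation}\label{eq:local}
z^2=x^2y^2 .
\end{equation}
Thus $\cT_p=\C\{x,y\}/(x^2y,xy^2)$, and there is an exact sequence
\begin{equation}\label{eq:T}
0\longrightarrow\C\,\tau\longrightarrow\cT\longrightarrow L\longrightarrow0 .
\end{equation}
Here $\tau$ is the section supported at $p$ given by the class of $xy$, and $L=\cT|_D$ is a line bundle on $D$. We have
\[
L\cong\cO_{Y_1}(D)|_D\otimes\cO_{Y_2}(D)|_D .
\]
Indeed, in a local embedding of $X_0$ in a threefold, $\cT$ is a quotient of $\cO(Y_1+Y_2)$, and $\cO(Y_1)$ restricts on $Y_2$ to $\cO_{Y_2}(D)$. Away from $p$ the resulting isomorphism is the canonical one of \cite{Fr}, so the local isomorphisms agree. In particular $\deg L=n_1+n_2$.

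A derivation of $\cO_{X_0}$ preserves both components and their intersection. It is therefore a pair of vector fields tangent to $D$ that agree on $D$. This gives
\begin{equation}\label{eq:Theta}
0\to\Theta_{X_0}\to\Theta_{Y_1}(-\log D)\oplus\Theta_{Y_2}(-\log D)\to\Theta_{D'}(-p)\oplus\Theta_{D''}(-p)\to0 .
\end{equation}
Each of $H^1(\Theta_{D'}(-p))$ and $H^1(\Theta_{D''}(-p))$ is one-dimensional, being the tangent space to the moduli of a pointed elliptic curve.

The surface $X_0$ is Gorenstein, and its dualizing sheaf restricts on $Y_i$ to $K_{Y_i}+D$. If both of these classes are ample, then every nearby smooth fiber of a deformation of $X_0$ has ample canonical class.

\medskip
\subsection{The diffeomorphism type of a smoothing}

Call a section of $L$ \emph{general} if it is nonzero at $p$ and has only simple zeros.

\begin{prop}\label{prop:topology}
Let $t:\cX\to\Delta$ be a proper flat family with central fiber $X_0$ whose Kodaira--Spencer class maps to a general section of $L$. Then the fibers over small $t\neq0$ are smooth and orientation-preservingly diffeomorphic to $Y_1\#_\phi Y_2$.
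\end{prop}

\begin{proof}
Near a point of $D\setminus\{p\}$, the Morse lemma with parameters writes $\cX$ as $uv=t\,h(w,t)$, where $h(w,0)$ represents the section. Away from its zeros, $\cX$ is smooth and the central fiber has normal crossings. At a zero we take $h$ as a coordinate and get $uv=tw$. This point has two small resolutions. Each blows up one of $Y_1,Y_2$ at a point of $D$, leaves the other unchanged, and makes the central fiber a normal crossing divisor. Resolve $n_1$ of the zeros on the side of $Y_1$ and the other $n_2$ on the side of $Y_2$. The fibers over $t\ne0$ do not change.

Near $p$ the family is $z^2-x^2y^2=th$ with $h(p)\neq0$. So $\cX$ is smooth at $p$, with coordinates $x,y,z$. After dividing $x$ and $z$ by $\sqrt h$ we have $t=z^2-x^2y^2$.

We now have a smooth threefold in which the divisor of $t$ is $\widetilde Y_1+\widetilde Y_2$, where $\widetilde Y_i$ is the blow-up of $Y_i$ at $n_i$ points of $D$. Write $t=s_1s_2$, where $s_1$ is the canonical section of $\mathcal L=\cO(\widetilde Y_1)$ and $s_2$ is a section of $\mathcal L^{-1}$. Trivialize $\mathcal L$ near $p$ so that $s_1=z-xy$ and $s_2=z+xy$. Let $\rho$ be a smooth function that equals $1$ on a small ball $U$ about $p$ and is supported in a slightly larger ball $U'$. For $\delta\in\C$ put
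\[
f_\delta=s_1\,(s_2+\delta\rho).
\]

We claim that for some $r>0$ and all $|\delta|<r$, the only possible critical values of $f_\delta$ of modulus less than $r$ are $0$ and $-\delta^2/4$. Outside $U'$ we have $f_\delta=t$, and this is clear. On $U$ it follows from
\[
f_\delta=(z+\delta/2)^2-(xy+\delta/2)^2 .
\]
On the shell $\overline{U'}\setminus U$, the map $(s_1,s_2)$ is a submersion to $\C^2$ off the $z$-axis, while on the $z$-axis $|t|=|z|^2$ is bounded below. Both conditions are open, so one of them holds at each point of the shell for small $\delta$. Where $(s_1,s_2+\delta\rho)$ is a submersion, $f_\delta$ can be critical only on its zero level. This proves the claim.

The set of small $(t,\delta)$ with $t\neq0,-\delta^2/4$ is connected. By Ehresmann's theorem, the level sets $f_\delta^{-1}(t)$ over this set are all diffeomorphic. For $\delta=0$ they are the fibers of our family.

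Now fix $\delta\neq0$. The zero set of $s_2+\delta\rho$ is a copy of $\widetilde Y_2$, since near $p$ it is a graph over the $(x,y)$-plane. It meets $\widetilde Y_1$ transversely along a surface $\Sigma$. In the $(x,y)$-coordinates of either side, $\Sigma$ is the resolution $2xy+\delta\rho=0$ of the node, and outside $U'$ it coincides with $D$. The two sections identify a neighborhood of $\Sigma$ with a neighborhood of the zero section of $(\mathcal L\oplus\mathcal L^{-1})|_\Sigma$, in such a way that $f_\delta$ is the product of the two coordinates. Hence for $0<|t|\ll|\delta|^2$ the level set $f_\delta^{-1}(t)$ is a fiber sum of $\widetilde Y_1$ and $\widetilde Y_2$ along $\Sigma$. By Lemma~\ref{lem:choices} it is $Y_1\#_\phi Y_2$.
\end{proof}

\medskip
\subsection{The hyperelliptic block}
\label{subsec:block}

Let $\zeta=e^{\pi i/3}$ and $E=\C/\Z[\zeta]$. Let $B=\C/\Gamma$ be any elliptic curve, and let $\chi$ be a homomorphism from $\Gamma$ onto the sixth roots of unity. Put
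\[
Y=(\C\times E)/\Gamma,\qquad \gamma\cdot(x,y)=(x+\gamma,\chi(\gamma)y).
\]
The projection $\pi:Y\to B$ has a fiber $F=\{x=0\}\cong E$ and a section $S=\{y=0\}\cong B$. We call $(Y,D)$, with $D=F\cup S$, a \emph{hyperelliptic pair}. We have $D\cdot F=D\cdot S=1$ and $D^2=2$. The curves $F$ and $6S$ are fibers of the two components of the finite map $Y\to B\times E/\langle\zeta\rangle$. Since $K_Y$ is torsion, $K_Y+D$ is ample.

\begin{lem}\label{lem:block}
A hyperelliptic pair has the following properties.
\begin{itemize}
\item[(i)] $H^2(\Theta_Y(-\log D))$ is one-dimensional.
\item[(ii)] The image of $H^1(\Theta_Y(-\log D))$ in $H^1(\Theta_F(-p))\oplus H^1(\Theta_S(-p))$ contains the second summand.
\item[(iii)] No first order deformation of the pair $(Y,D)$ smooths the node of $D$.
\end{itemize}
\end{lem}

\begin{proof}
Let $N$ be the flat line bundle on $B$ defined by $\chi$. It has order six, so $N$ and $N^{\pm2}$ have no cohomology. The two coordinate directions give
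\[
\Theta_Y=\cO_Y\oplus\pi^*N,\qquad
\Theta_Y(-\log D)=\cO_Y(-F)\oplus\pi^*N(-S).
\]
We also have $K_Y=\pi^*N^{-1}$, $R^1\pi_*\cO_Y=N$ and $\pi_*\cO_Y(S)=\cO_B$. Let $o$ be the origin of $B$.

(i) By Serre duality, $H^2$ of the first summand is dual to $H^0(B,N^{-1}(o))\cong\C$, and $H^2$ of the second is dual to $H^0(B,N^{-2})=0$.

(ii) Vector fields in the summand $\cO_Y(-F)$ vanish on $F$. Restriction to the section $S$ maps $\pi^*H^1(B,\cO_B(-o))$ isomorphically onto $H^1(\Theta_S(-p))$.

(iii) By the Leray spectral sequence, $H^1(\pi^*N)=0$ and $H^1(\cO_Y)=H^1(\cO_B)$. As $H^1(\cO_B(-o))\to H^1(\cO_B)$ is onto, so is $H^1(\Theta_Y(-\log D))\to H^1(\Theta_Y)$. Therefore every first order deformation of $Y$ contains a locally trivial deformation of $D$. Any other deformation of $D$ inside it differs from this one by a section of $\cO_Y(D)|_D$, and it smooths the node only if that section is nonzero at $p$. But $\cO_Y(D)|_F=\cO_F(p)$, and on an elliptic curve every section of $\cO_F(p)$ vanishes at $p$.
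\end{proof}

\medskip
\subsection{Cancelling the obstruction}

Parts (i) and (iii) of Lemma~\ref{lem:block} both look like obstacles to smoothing. The next theorem plays one against the other.

\begin{thm}\label{thm:smoothing}
Let $(Y_1,D_1)$ be a hyperelliptic pair, and let $(Y_2,D_2)$ be a nodal pair such that $D_2$ meets each of its components positively. Suppose that one of the following holds.
\begin{itemize}
\item[(A)] $H^2(\Theta_{Y_2}(-\log D_2))=0$, and $H^1(\Theta_{Y_2}(-\log D_2))\to H^1(\Theta_{\phi(F)}(-p))$ is nonzero.
\item[(B)] $B=E$, $(Y_2,D_2)=(Y_1,D_1)$, and $\phi$ exchanges $F$ and $S$ by the identity of $E$.
\end{itemize}
Then $X_0$ deforms to a smooth complex surface $X$ that is orientation-preservingly diffeomorphic to $Y_1\#_\phi Y_2$. In case {\rm(A)} we also have $H^2(\Theta_X)=0$.
\end{thm}

\begin{proof}
In case (A) let $G$ be trivial. In case (B) let $G$ be generated by the involution $\iota$ of $X_0$ that exchanges $Y_1$ and $Y_2$ by the identity map. It is well defined because $\phi^2={\rm id}$. Use the coordinates of Subsection~\ref{subsec:block} on $Y_1$, and the same coordinates in the opposite order on $Y_2$. Then $\iota$ acts on (\ref{eq:local}) by $(x,y,z)\mapsto(y,x,-z)$. So $\iota$ fixes $\tau$ and acts trivially on the fiber $L_p$.

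\smallskip
\emph{Step 1: $H^2(\Theta_{X_0})^G$ is one-dimensional.}
The last map of (\ref{eq:Theta}) is surjective on $H^1$. Indeed, Lemma~\ref{lem:block}(ii) for $Y_1$ gives the summand belonging to $S$. The summand belonging to $F$ is then reached by hypothesis in case (A), and by Lemma~\ref{lem:block}(ii) for $Y_2$ in case (B). Hence
\[
H^2(\Theta_{X_0})=H^2(\Theta_{Y_1}(-\log D))\oplus H^2(\Theta_{Y_2}(-\log D)).
\]
In case (A) this is $\C\oplus0$. In case (B) it is $\C\oplus\C$, and $\iota$ exchanges the summands.

\smallskip
\emph{Step 2: $H^1(\cT)=0$, and $L$ has a general invariant section.}
The bundle $L$ has degree at least two on each component of $D$. The sequence
\[
0\to L|_{D''}(-p)\to L\to L|_{D'}\to0
\]
gives $H^1(L)=0$, and (\ref{eq:T}) gives $H^1(\cT)=0$. On each component $L$ is base point free, so it has a section with simple zeros that is nonzero at $p$. In case (A) we scale two such sections to agree at $p$. In case (B) we take one on $D'$ and its image under $\iota$ on $D''$. These agree at $p$, because $\iota$ acts trivially on $L_p$.

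\smallskip
\emph{Step 3: $\partial\tau\neq0$.}
Suppose not. By (\ref{eq:five}) there is a first order deformation of $X_0$ with local class $2\tau$. It is locally trivial away from $p$, and near $p$ it is
\[
z^2=x^2y^2+2\epsilon xy=(xy+\epsilon)^2,\qquad \epsilon^2=0 .
\]
So it is everywhere locally the union of two subspaces that are smooth over $\C[\epsilon]$. These are intrinsic: the ideal of the $i$th one consists of the functions whose restriction to the open set $Y_i\setminus D$ of the deformed space is zero. They therefore glue to deformations $\mathcal Y_1,\mathcal Y_2$ of $Y_1,Y_2$. The intersection $\mathcal Y_1\cap\mathcal Y_2$ is a deformation of $D$ inside $\mathcal Y_1$, and near $p$ it is given by $xy=-\epsilon$. This contradicts Lemma~\ref{lem:block}(iii).

\smallskip
\emph{Step 4: conclusion.}
By Steps 1 and 3, $\partial\tau$ spans $H^2(\Theta_{X_0})^G$. Together with Step 2 and (\ref{eq:five}), this gives $(T^2)^G=0$. Using (\ref{eq:T}), lift a general invariant section of $L$ to an invariant section of $\cT$. After adding a multiple of $\tau$, the lift lies in the kernel of $\partial$, so it comes from some $v\in(T^1)^G$. Lemma~\ref{lem:arc} and Proposition~\ref{prop:topology} now produce $X$.

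In case (A) we have $T^2=0$, which by Serre duality says that $H^0(\Omega^1_{X_0}\otimes\omega_{X_0})=0$. The fibers of $\cX$ are reduced local complete intersections, so $\Omega^1_{\cX/\Delta}\otimes\omega_{\cX/\Delta}$ is flat over $\Delta$. By semicontinuity $H^0(\Omega^1_X\otimes K_X)=0$, that is, $H^2(\Theta_X)=0$.
\end{proof}

The following lemma supplies the vanishing required in case (A).

\begin{lem}\label{lem:ruled}
Let $(R,D)$ be a nodal pair in which $R$ is a ruled surface with fiber $f$ and $D\cdot f\leq3$. Then $H^2(\Theta_R(-\log D))=0$.
\end{lem}

\begin{proof}
The dual space is $H^0(\Omega^1_R(\log D)\otimes K_R)$. On a general fiber, $\Omega^1_R(\log D)$ is an extension of $\cO(D\cdot f-2)$ by $\cO$, and $K_R$ restricts to $\cO(-2)$. So every section vanishes on a general fiber.
\end{proof}

\medskip
\section{Complex structures on small exotic 4-manifolds}
\label{sec:examples}

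Both $X_5$ and $X_7$ are fiber sums in which one summand is $(S^1\times M_K)\#2\CPb$. The genus two surface in it is the resolved union of a fiber, with homology basis $a,b$, and a section, with homology basis $c,d$. In the Appendix we check that this configuration is a hyperelliptic pair with
\[
a=1,\qquad b=\zeta^2,
\]
and that $c,d$ may be taken to be any positive basis of any lattice $\Gamma\subset\C$. We use this freedom to make the gluing maps of \cite{ABP} holomorphic.

\medskip
\subsection{The exotic $\CP\#5\CPb$}
\label{subsec:five}

By \cite[Section 3.3]{ABP}, the manifold $X_5$ is the fiber sum of two copies of $(S^1\times M_K)\#2\CPb$, glued by
\[
a\mapsto c',\quad b\mapsto d',\quad c\mapsto a',\quad d\mapsto b' .
\]
Choose $c=1$ and $d=\zeta^2$. Then $B=E$, and this gluing is induced by the map $\phi$ of case (B) of Theorem~\ref{thm:smoothing}. By Lemma~\ref{lem:choices} we have $X_5\cong Y\#_\phi Y$. So $X_5$ is diffeomorphic to a smoothing of $Y\cup_D Y$. Since $K_Y+D$ is ample, the smoothing has ample canonical class.

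\begin{rmk}
The model from which $X_5$ is reverse engineered is complex as well. It is the corresponding sum of two copies of $(E\times E)\#2\CPb$. After exchanging the factors in one copy, the gluing becomes the identity of $D=(E\times0)\cup(0\times E)$. Let $\theta$ define $D$, and let $s\in H^0(\cO(2D))$ be generic. Proposition~\ref{prop:topology}, applied to $z^2=\theta^2+ts$, identifies the model with a double cover of $E\times E$. So the four Luttinger surgeries of \cite{ABP} lead from a manifold underlying an irregular surface of general type to one underlying a simply-connected surface of general type.
\end{rmk}

\medskip
\subsection{The exotic $\CP\#7\CPb$}
\label{subsec:seven}

By \cite[Section 3.2]{ABP}, the second summand of $X_7$ is $(S^2\times T^2)\#4\CPb$. Its genus two surface is obtained by resolving the union of two parallel tori and a sphere. The gluing sends $a,b$ to the standard basis of the first torus, and $c,d$ to the negative of the standard basis of the second.

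Let $q\in E$ be a point of order two, and let $m$ be the meromorphic section of $M=\cO_E(0-q)$ with a simple zero at $0$ and a simple pole at $q$. Let $R\to E$ be the ruled surface that compactifies $M$. Denote its zero section by $S_0$, its section at infinity by $S_\infty$, and the closure of the graph of $m$ by $S_1$. Then $S_0$ and $S_1$ meet transversely at one point, $S_0^2=0$ and $S_1^2=2$. So $(R,S_0\cup S_1)$ is a nodal pair with $n_2=4$.

Since $\deg M=0$, we can identify $R$ smoothly with $S^2\times T^2$ so that $S_0$ and $S_\infty$ become parallel tori. For large $\lambda$, the graph of $\lambda m$ is the resolution of the union of $S_\infty$ and the fiber over $0$. Hence resolving $S_0\cup S_1$ gives the genus two surface of \cite{ABP}, up to isotopy.

Take $1,\zeta^2$ as the standard basis of $T^2=E$, and choose $c=-1$ and $d=-\zeta^2$. Then $B=E$. The gluing of \cite{ABP} is induced by the isomorphisms $F\to S_0$ and $S\to S_1$ that are the identity of $E$. So $X_7\cong Y\#_\phi R$.

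We verify case (A) of Theorem~\ref{thm:smoothing}. The curve $S_0+S_1$ has degrees $1$ and $3$ on its components, and Lemma~\ref{lem:ruled} gives the vanishing of $H^2$. The pair $(R,S_0\cup S_1)$ can be built from any elliptic curve with a point of order two. Varying that curve gives a class in $H^1(\Theta_R(-\log D))$ with nonzero image in $H^1(\Theta_{S_0}(-p))$.

Thus $X_7$ is diffeomorphic to a complex surface $X$ with $H^2(\Theta_X)=0$. It is shown in \cite{ABP} that $X_7$ is irreducible, so $X$ is minimal. By (\ref{eq:numbers}) we have $K^2=2e+3\sigma=2$. A minimal surface with $K^2>0$ is of general type or rational, and minimal rational surfaces have $K^2\geq8$. So $X$ is of general type, and by Theorem~\ref{thm:BW} we may assume that its canonical class is ample.

Both $X_5$ and $X_7$ have $b_2^+=1$, so $p_g=0$. With Theorem~\ref{thm:AY}, we arrive at our main result.

\begin{thm}\label{thm:main}
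For $k=5$ and $k=7$, the exotic symplectic $\CP\#k\CPb$ constructed in \cite{ABP} is orientation-preservingly diffeomorphic to a complex surface with ample canonical class, $p_g=0$ and $K^2=9-k$. In particular, it admits an Einstein metric of negative scalar curvature.
\end{thm}

It follows that the infinite nonsymplectic families of \cite[Section 4.2]{ABP} in these two homeomorphism types arise from complex surfaces of general type, by surgeries on a single nullhomologous torus.

\medskip
\subsection{An exotic $\CP\#6\CPb$}
\label{subsec:six}

Odd signature requires a different second block (compare \cite{AP2}). Let $R={\rm Sym}^2E$, ruled over $E$ by the sum map, with fiber $f$. With $q$ as above, put
\[
D'=\{\{0,x\}\mid x\in E\},\qquad D''=\{\{x,x+q\}\mid x\in E\}\cong E/\langle q\rangle .
\]
The curve $D'$ is an ample section of square $1$, and $K_R\equiv-2D'+f$. The curve $D''$ is a bisection which meets $D'$ transversely, and only at $\{0,q\}$. Hence $D''\equiv2D'-f$. So $D=D'+D''$ has degrees $2$ and $1$ on its components, $D^2=3$, $D\cdot f=3$, and $K_R+D\equiv D'$ is ample.

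Take a hyperelliptic pair with $B=D''$, and let $\phi$ identify $F$ with $D'$ and $S$ with $D''$. Case (A) of Theorem~\ref{thm:smoothing} holds, by Lemma~\ref{lem:ruled} and by varying $(E,q)$ as before. So $X_6=Y\#_\phi R$ is diffeomorphic to a complex surface with ample canonical class.

The group $\pi_1(\Sigma)$ surjects onto both $\pi_1(Y)$ and $\pi_1(R)\cong\Z^2$. So $\pi_1(X_6)$ is a quotient of $\pi_1(R)$, and is abelian. It is generated by $\pi_1(F)=\Z[\zeta]$, because $F$ is glued to a section of $R$. Some loop of $S$ acts on $\pi_1(F)$ as multiplication by $\zeta$, and $1-\zeta$ is a unit. Therefore $\pi_1(X_6)=1$. By (\ref{eq:numbers}) we have $e=9$ and $\sigma=-5$, and Freedman's theorem \cite{Fre} identifies the homeomorphism type. A surface of general type is not diffeomorphic to a rational surface \cite{FQ}, so we obtain the following.

\begin{thm}\label{thm:six}
The fiber sum $X_6$ is homeomorphic but not diffeomorphic to $\CP\#6\CPb$. It is diffeomorphic to a complex surface with ample canonical class, $p_g=0$ and $K^2=3$.
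\end{thm}

\medskip
\section{Open questions}
\label{sec:questions}

Two questions are left open by these constructions.

\subsection*{Question 1} Is the exotic $\CP\#3\CPb$ of \cite{AP1,ABP} diffeomorphic to a complex surface?

The expected number of moduli of a surface with $p_g=q=0$ is $10-2K^2$. It is positive for our three examples, and equals $-2$ here. In case (B) of Theorem~\ref{thm:smoothing} we already needed a symmetry to handle two obstructions with the single class $\tau$. A positive answer would seem to require a further idea.

\subsection*{Question 2} Are the surfaces of Theorems~\ref{thm:main} and \ref{thm:six} deformation equivalent to those of \cite{LP,PPS1,PPS2}?

A positive answer would show that reverse engineering and rational blowdown produce the same smooth manifolds in these cases. Our results place both sets of examples in the same moduli spaces of surfaces of general type, so the comparison can now be approached by studying the connected components of those spaces.

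\medskip
\section{Appendix}
\label{sec:appendix}

Here we identify the block of \cite{ABP} with a hyperelliptic pair. In the Appendix of that paper, $S^1\times M_K$ is obtained from $T^4=(c\times d)\times(a\times b)$ by two Luttinger surgeries. They take place away from a fiber $F=a\times b$ and a section $S=c\times d$. The result is the product of the circle $c$ with a torus bundle over the circle $d$. Its monodromy fixes the point where $S$ meets $F$, and acts on $H_1(F)$ by
\[
a\mapsto a+b,\qquad b\mapsto-a .
\]
A diffeomorphism of a pointed torus is isotopic, fixing the point, to a linear one. So these data determine the triple $(S^1\times M_K,F,S)$.

Identify $F$ with $E$ by $a=1$ and $b=\zeta^2$. This preserves orientation. Since $\zeta=1+\zeta^2$ and $\zeta^3=-1$, the monodromy becomes multiplication by $\zeta$. Now identify $S$ with $\C/\Gamma$ by sending $c,d$ to any positive basis of any lattice $\Gamma$. Define $\chi(c)=1$ and $\chi(d)=\zeta^{\pm1}$, the sign depending only on the convention for mapping tori. Then $(S^1\times M_K,F\cup S)$ is the hyperelliptic pair of Subsection~\ref{subsec:block} associated with $\chi$. The complex orientations of $F$, $S$ and $Y$ agree with the symplectic ones.

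\end{document}
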